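\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Complex structures on compact solvmanifolds]
{Complex structures on compact solvmanifolds of dimension six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an orientable solvmanifold of even dimension at least six admits complex structures whenever it is a torus bundle over $T^2$. This gives, in each such dimension, complex structures on nilmanifolds which have no left-invariant one. We also determine, up to finite covering, all six-dimensional solvmanifolds which admit a complex structure with a non-constant meromorphic function. A six-dimensional nilmanifold admits such a structure exactly when its Lie algebra is metabelian, which holds for $32$ of the $34$ isomorphism classes.
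\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the existence of complex structures, left-invariant or not, on compact solvmanifolds of dimension greater than four. We construct such structures on torus bundles over $T^2$ with arbitrary monodromy (see Theorem 1). We then show that in dimension six these bundles and one further family account, up to finite covering, for all solvmanifolds with a complex structure of positive algebraic dimension (see Theorem 2).
\smallskip

By a {\em solvmanifold} we mean a compact quotient $D\backslash G$ of a simply connected solvable Lie group by a closed subgroup. It is a {\em nilmanifold} when $G$ is nilpotent. A complex structure is {\em left-invariant} when it descends from a left-invariant complex structure on $G$.
\smallskip

In dimension four the problem was solved by Hasegawa \cite{H1}. He proved that the complex surfaces diffeomorphic to solvmanifolds are the complex tori and the hyperelliptic, Kodaira and Inoue surfaces, and that all their complex structures are left-invariant. In dimension six there are other complex structures. Blanchard and Sommese found them on the torus \cite{Bl,So} (see also \cite{Ca}), and Hasegawa found them on a complex parallelizable solvmanifold \cite{H2}. These manifolds, however, carry left-invariant complex structures as well. The general existence results known to us concern the left-invariant case. Thus Salamon \cite{Sa} showed that exactly $18$ of the $34$ six-dimensional nilpotent Lie algebras have a complex structure, and Barberis, Moroianu and Tolcachier \cite{BMT} showed that exactly three eight-dimensional $2$-step nilpotent Lie algebras have none. Our first result makes no assumption of this kind on the Lie algebra.

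\begin{theorem}
Let $M$ be an orientable solvmanifold of dimension $2n+2\ge 6$ whose fundamental group is an extension
$$0\to\Z^{2n}\to\Gamma\to\Z^2\to 0 .$$
Then $M$ admits complex structures. More precisely, for every elliptic curve $C$ there are complex structures on $M$, with holomorphic submersions $f:M\to C$ whose fibers are complex tori, such that $K_M^{-1}=f^*L$ for line bundles $L$ of arbitrarily large degree.
\end{theorem}

The bound on the dimension is sharp, since the four-dimensional nilmanifolds with $b_1=2$ are torus bundles over $T^2$ and have no complex structure \cite{H1}. In every even dimension at least six, Theorem 1 gives complex structures on nilmanifolds which have no left-invariant one (see Section 4); we know of no earlier example of this. For the manifolds it covers, the theorem answers Yau's question whether a compact almost complex manifold of dimension at least six is complex \cite[Problem 52]{Y}.
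\smallskip

The next result is a six-dimensional counterpart of Hasegawa's classification.

\begin{theorem}
A six-dimensional solvmanifold has a finite covering which admits a complex structure with a non-constant meromorphic function if and only if it has a finite covering diffeomorphic to one of the following:
\begin{itemize}
\item[(I)] a $T^4$-bundle over $T^2$;
\item[(II)] a holomorphic fiber bundle over an elliptic curve, with fiber an Inoue surface of type $S^+$ and structure group $\C^*$.
\end{itemize}
\end{theorem}

For nilmanifolds no covering is needed. Recall that a Lie algebra is {\em metabelian} if its commutator ideal is abelian. We write $(0,0,12,\dots)$ for the Lie algebra with $de^1=de^2=0$, $de^3=e^1\wedge e^2$, and so on.

\begin{theorem}
A six-dimensional nilmanifold admits a complex structure with a non-constant meromorphic function if and only if its Lie algebra is metabelian, that is, if and only if its Lie algebra is neither of
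$$(0,0,12,13,14,34+52),\qquad (0,0,12,13,14+23,34+52).$$
Moreover, every eight-dimensional $2$-step nilmanifold admits a complex structure.
\end{theorem}

We do not decide whether the remaining six-dimensional solvmanifolds admit complex structures without non-constant meromorphic functions (see Section 7).
\smallskip

The idea of letting the complex structure of a torus vary over a curve is due to Blanchard \cite{Bl}; his examples and those of Sommese have trivial monodromy. Viaclovsky \cite{Vi} recently used twistor conics and comb smoothing to raise the degree of the period map of a given torus fibration on $S^6$. In our situation no period map is given. We first construct an unobstructed one for finite monodromy, then deform the monodromy slightly, and finally enlarge the deformation by an isogeny of the base. The proof of Theorem 2 uses the algebraic reduction, as Catanese, Oguiso and Peternell \cite{COP} did for threefolds homotopy equivalent to a torus.

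\section{Basic results on solvmanifolds}

We use the following known facts. The {\em rank} of a polycyclic group means its Hirsch length, and {\em virtually} means after passing to a subgroup of finite index.

\begin{itemize}
\item[(1)] The fundamental group of a solvmanifold $M$ is torsion-free and polycyclic, of rank $\dim M$. Solvmanifolds with isomorphic fundamental groups are diffeomorphic (Mostow \cite{Mo}). Finite coverings of solvmanifolds are solvmanifolds.
\item[(2)] A polycyclic group $\Gamma$ is virtually an extension of a free abelian group by a torsion-free nilpotent normal subgroup. Every subgroup of $\Gamma$ is an intersection of subgroups of finite index (see \cite{Se}). Hence a subgroup of finite index in $\Delta\subset\Gamma$ has the form $\Delta\cap\Gamma'$ with $\Gamma'$ of finite index in $\Gamma$.
\item[(3)] A polycyclic fundamental group of a projective manifold is virtually nilpotent (Arapura and Nori \cite{AN}).
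\end{itemize}

We say that a group is {\em of type I} if it has a free abelian normal subgroup $\Lambda$ of finite rank with quotient $\Z^2$. Put $V=\Lambda\otimes\R$. The action of $\Z^2$ on $\Lambda$ defines a flat vector bundle $\cV$ over $T^2$ with fiber $V$. It also defines a local system of lattices in $\cV$, again denoted by $\Lambda$, and a bundle of groups $\cT=\cV/\Lambda$.

\begin{proposition}
A solvmanifold whose fundamental group $\Gamma$ is of type I is diffeomorphic to a smooth $\cT$-torsor over $T^2$.
\end{proposition}

\begin{proof}
Let $a,b\in\Gamma$ lift a basis of $\Z^2$ and act on $\Lambda$ by $A,B$, and put $v=aba^{-1}b^{-1}\in\Lambda$. Choose logarithms $\alpha,\beta\in{\rm End}(V_\C)$ which are polynomials in $A,B$ respectively, and whose eigenvalues have imaginary part in $(-\pi,\pi]$. They commute. With $\varphi(x)=(e^x-1)/x$, the operators $\varphi(\alpha)$ and $\varphi(\beta)$ are invertible. Let $G$ be the simply connected solvable group with Lie algebra $V_\C\oplus\R x\oplus\R y$, where $V_\C$ is an abelian ideal and
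$$[x,u]=\alpha u,\qquad [y,u]=\beta u,\qquad [x,y]=\varphi(\alpha)^{-1}\varphi(\beta)^{-1}v\qquad(u\in V_\C).$$

The group commutator of $\exp x$ and $\exp y$ is $\varphi(\alpha)\varphi(\beta)[x,y]=v$. Indeed, if $\alpha$ is invertible and $\alpha u=[x,y]$, then $y-u$ commutes with $x$ and $\exp y=(\varphi(\beta)u)\cdot\exp(y-u)$, which gives the formula. The general case follows by replacing $\alpha$ with $\alpha+c$ and letting the scalar $c$ tend to $0$.

Thus $\Lambda$, $\exp x$ and $\exp y$ generate a copy of $\Gamma$ in $G$, which normalizes $iV$. The subgroup $D=\Gamma\cdot iV$ is closed, and $D\backslash G$ is a solvmanifold with fundamental group $\Gamma$. Left translation makes $iV\backslash G\to\R^2$ a $\Gamma$-equivariant principal $V$-bundle, so $D\backslash G$ is a $\cT$-torsor. The proposition now follows from (1).
\end{proof}

\begin{proposition}
Let $\Gamma$ be a torsion-free nilpotent group of rank $6$, with rational Lie algebra $\g$. Then $\Gamma$ is of type I if and only if $\g$ is metabelian. If $\g$ is not metabelian, then it is $5$-step nilpotent, $b_1(\Gamma)=2$, and the center of $\Gamma$ has rank $1$.
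\end{proposition}

\begin{proof}
The group $\Gamma$ is of type I exactly when $\g$ has a four-dimensional abelian subspace containing $\g^2=[\g,\g]$, and this forces $\g$ to be metabelian. Conversely, let $\g^2$ be abelian and let $\mathfrak a$ be a maximal abelian subspace containing it. Then $\mathfrak a$ is an ideal equal to its own centralizer, so $\g/\mathfrak a$ is an abelian Lie algebra of nilpotent endomorphisms of $\mathfrak a$. If $\dim\mathfrak a\le3$, such an algebra has dimension at most $2$, contradicting $\dim\g=6$. Hence $\dim\g^2\le4\le\dim\mathfrak a$, and the required subspace exists.

Suppose now that $[\g^2,\g^2]\ne0$, and let $\g^k$ denote the lower central series. If $\dim\g^2/\g^3\ge2$, then $b_1\ge3$ and $\dim \g^3\le1$, so that $[\g^2,\g^2]\subset\g^4=0$. Hence $\dim\g^2/\g^3=1$, and $0\ne[\g^2,\g^2]=[\g^2,\g^3]\subset\g^5$. It follows that $\g$ is $5$-step nilpotent and $b_1=2$. If the center had dimension at least $2$, the quotient by it would be at most $3$-step nilpotent, and $\g^5$ would vanish.
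\end{proof}

\section{Torus bundles over $T^2$ with complex structures}

In this section we prove Theorem 1. Let $C$ be an elliptic curve and $\cV$ a flat real vector bundle of rank $2n$ on $C$. A {\em period bundle} for $\cV$ is a holomorphic subbundle $\cF\subset\cV_\C$ with $\cF\oplus\overline{\cF}=\cV_\C$. We write $\cE=\cV_\C/\cF$. We need two known theorems.

\begin{itemize}
\item[(A)] Let $Z\to C$ be a smooth morphism from a projective manifold onto a curve, with rationally connected fibers. Then any finite set of points in distinct fibers lies on a section (Graber, Harris and Starr \cite{GHS}, together with Koll\'ar, Miyaoka and Mori \cite{KMM}).
\item[(B)] Let $W_t$ be a complex analytic family of compact complex manifolds, and $S_0\subset W_0$ a compact submanifold whose normal bundle has vanishing $H^1$. Then $S_0$ extends to an analytic family of compact submanifolds $S_t\subset W_t$ for small $t$ (Kodaira \cite{Ko}).
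\end{itemize}

\begin{lemma}
If $\cV$ is oriented and has finite monodromy, and $n\ge2$, then $\cV$ has a period bundle with $H^1(C,\Hom(\cF,\cE))=0$ and $\deg\cE>0$.
\end{lemma}

\begin{proof}
Choose a parallel inner product on $\cV$ and extend it bilinearly to $\cV_\C$. Since $\cV$ is oriented, one of the two families of maximal isotropic subspaces defines a bundle $Z\to C$. It is a submanifold of the Grassmann bundle of $\cV_\C$, hence projective, and its fiber ${\rm SO}(2n)/{\rm U}(n)$ is rational. An isotropic subspace contains no non-zero real vector, so every holomorphic section of $Z$ is a period bundle.

Trivialize $\cV$ by parallel sections over a disc. The intersection of all the subspaces in our family is a proper ${\rm SO}(2n,\C)$-invariant subspace of $\C^{2n}$, so it is zero because $n\ge2$. Hence there are finitely many members $F_1,\dots,F_k$ with $\bigcap F_j=0$. By (A) there is a period bundle $\cF$ which takes the values $F_1,\dots,F_k$ at $k$ distinct points of the disc.

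As $K_C$ is trivial, $H^1(C,\Hom(\cF,\cE))$ is dual to $H^0(C,\Hom(\cE,\cF))$. An element $\phi$ of the latter space gives a holomorphic endomorphism
$$\cV_\C\to\cE\xrightarrow{\ \phi\ }\cF\subset\cV_\C .$$
On a finite covering of $C$ which trivializes $\cV$, this endomorphism is constant. Its image is therefore parallel, and lies in every $F_j$. Thus $\phi=0$. On the same covering $\cF$ defines a non-constant map to a Grassmannian, so $\deg\cE>0$.
\end{proof}

\begin{proposition}
Every oriented flat real vector bundle $\cV$ of rank $2n\ge4$ on an elliptic curve has period bundles with $\deg\cE$ arbitrarily large.
\end{proposition}

\begin{proof}
The monodromy is given by commuting matrices $A,B$ of positive determinant. Let $A_0$ be the involution which is $-1$ on the generalized eigenspaces of the negative eigenvalues of $A$, and $+1$ on the other generalized eigenspaces. Then $\det A_0=1$, and $A_0A$ has a real principal logarithm $\xi$. Both $A_0$ and $\xi$ are polynomials in $A$. Define $B_0$ and $\eta$ from $B$ in the same way. The four matrices $A_0,B_0,\xi,\eta$ commute, so
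$$(A_0e^{t\xi},\ B_0e^{t\eta}),\qquad t\in\C,$$
defines a holomorphic family of flat complex vector bundles on $C$. For real $t$ the member of the family is the complexification of a flat real bundle $\cV_t$, and $\cV_1=\cV$.

The bundle $\cV_0$ is oriented and has finite monodromy. Take a period bundle $\cF_0$ for it as in Lemma 1, and put $d=\deg\cE_0>0$. Let $W_t\to C$ be the Grassmann bundles of $n$-planes in the members of the family. Then $\cF_0$ is a section of $W_0$ with normal bundle $\Hom(\cF_0,\cE_0)$. By (B) it extends to submanifolds of $W_t$, which are again sections for small $t$. These sections define subbundles $\cF_t$ whose quotients have degree $d$. The condition $\cF_t\cap\overline{\cF_t}=0$ is open and $C$ is compact, so $\cF_t$ is a period bundle for $\cV_t$ when $t$ is real and small.

Let $N$ be a large odd integer, and $[N]:C\to C$ the multiplication by $N$. The monodromy of $[N]^*\cV_{1/N}$ is
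$$\big((A_0e^{\xi/N})^N,\ (B_0e^{\eta/N})^N\big)=(A,B).$$
Hence $[N]^*\cF_{1/N}$ is a period bundle for $\cV$, and its quotient has degree $N^2d$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Proposition 1, we may regard $M$ as a smooth $\cT$-torsor over $T^2$, and we identify $T^2$ with $C$. The bundle $\cV$ is orientable because $M$ is. Take a period bundle from Proposition 3. The projection $\cV\to\cE$ is an isomorphism of real vector bundles, and it takes parallel sections to holomorphic sections. Thus $\cT=\cE/\Lambda$ becomes a holomorphic family of complex tori. The sequence of sheaves
$$0\to\Lambda\to\cO(\cE)\to\cO(\cT)\to0$$
is exact, and maps to the corresponding sequence of sheaves of smooth sections. The smooth sequence gives $H^1(C,C^\infty(\cT))\cong H^2(C,\Lambda)$. Since $H^2(C,\cO(\cE))=0$, the map $H^1(C,\cO(\cT))\to H^2(C,\Lambda)$ is surjective.

Every smooth $\cT$-torsor can therefore be glued from pieces of $\cT$ by translations along holomorphic sections. This gives a complex structure on $M$ for which $f:M\to C$ is a holomorphic submersion with complex tori as fibers. The relative tangent bundle is $f^*\cE$, so $K_M^{-1}=f^*\det\cE$.
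\end{proof}

\begin{remark}
We have $h^0(K_M^{-1})=\deg\cE$, so infinitely many of these structures are pairwise non-isomorphic. If $M$ is a nilmanifold, none of them is left-invariant, because left-invariant complex structures on nilmanifolds have trivial canonical bundle \cite{BDV}.
\end{remark}

\section{Examples}

\begin{example}
Let $\Gamma=\Z^{2n+1}\rtimes_A\Z$, where $n\ge2$ and $A$ is a single unipotent Jordan block. The image of $A-1$ is a normal subgroup $\Z^{2n}$ with quotient $\Z^2$, so the corresponding nilmanifold admits complex structures. Its Lie algebra is filiform, and has no complex structure by a theorem of Goze and Remm \cite{GR}.
\end{example}

\begin{example}
Let $S$ be an orientable solvmanifold with fundamental group $\Z^3\rtimes\Z$. Then $S\times T^2$ is of type I, and so admits complex structures. This applies to all three classes of four-dimensional solvmanifolds without complex structure in \cite[Example 2]{H1}. In the same way, the product of any two orientable $T^2$-bundles over the circle admits complex structures.
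\end{example}

\begin{example}
An Inoue surface $S$ of type $S^+$ is a quotient of ${\bf H}\times\C$ by a group $\Delta$ of transformations
\begin{equation}\label{inoue}
k:(w,z)\mapsto\big(\lambda(k)w+b(k),\ z+a(k)w+c(k)\big),
\end{equation}
where $\lambda(k)>0$ and $a(k),b(k)$ are real \cite{In}. The center of $\Delta$ is generated by a translation $g:z\mapsto z+c(g)$ with $c(g)\in\R\setminus\{0\}$. The quotient $\Delta/\langle g\rangle$ is $\Z^2\rtimes_A\Z$ with $A$ hyperbolic. The translations in $z$ define an action of $\C/c(g)\Z\cong\C^*$ on $S$.

We say that a group is {\em of type II} if it is obtained from $\Delta\times H$ by identifying the two copies of $\langle g\rangle$, where $H$ is a central extension of $\Z^2$ by $\langle g\rangle$. Such an $H$ is the fundamental group of a principal $\C^*$-bundle $P$ over an elliptic curve. The associated bundle $P\times_{\C^*}S$ is as in Theorem 2 (II), and its fundamental group is the given group of type II.

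This bundle is a solvmanifold. Indeed, $S=\Delta\backslash G_1$ for a solvable group $G_1$ whose center acts by the real translations in $z$ \cite[Section 3]{H1}. The circle bundle of $P$ is $H\backslash G_2$, where $G_2$ is $\R^3$ or the Heisenberg group. Our bundle is the quotient of the product of these two manifolds by a central circle, so $G_1\times G_2$ acts transitively on it.
\end{example}

\section{Surfaces of class VII and families of surfaces}

We refer to \cite{BHPV} for the classification of surfaces. A blow-up of a surface is allowed to be the surface itself.

Let $F$ be of class VII, so that $b_1(F)=1$ and $\kappa(F)=-\infty$. Then $\chi(\cO_F)=0$, and $H^1(F,\C)\to H^1(F,\cO)$ is an isomorphism. A character $\lambda$ of $H_1(F,\Z)/{\rm torsion}\cong\Z$ defines a flat line bundle $L_\lambda$, which is holomorphically trivial only for $\lambda=1$. We use two theorems on minimal surfaces of class VII.

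\begin{itemize}
\item[(C)] If $b_2=0$, the surface is a Hopf surface or an Inoue surface \cite{LYZ,Te}.
\item[(D)] If $b_2>0$ and there is a divisor $D\ne0$ with $D^2=0$, the surface is one of Enoki's surfaces; in particular its fundamental group is $\Z$ \cite{En}.
\end{itemize}

The next lemma is close to the results of Apostolov and Dloussky \cite{AD} on the twisted cohomology of these surfaces.

\begin{lemma}
If the fundamental group of a surface $F$ of class VII has a polycyclic quotient $\Delta$ of rank at least $2$, then $F$ is a blow-up of an Inoue surface.
\end{lemma}

\begin{proof}
We may assume that $F$ is minimal. Hopf surfaces have virtually cyclic fundamental group, so by (C) it suffices to exclude $b_2(F)>0$. In that case $K_F^2=-b_2<0$. The intersection form is negative definite, so adjunction and minimality give $K_F\cdot D\ge0$ for every curve $D$. Every finite covering of $F$ is again a minimal surface of class VII with $b_2>0$. In particular, all subgroups of finite index in $\Delta$ have $b_1\le1$.

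By (2) of Section 2, after a finite covering we have $\Delta=N\rtimes\Z$ with $N\ne1$ torsion-free and nilpotent. The generator of $\Z$ acts on $H_1(N,\Q)$ by an invertible integral matrix. No eigenvalue is a root of unity, since otherwise a subgroup of finite index would have $b_1\ge2$. Hence there are at least two distinct eigenvalues. They give distinct non-trivial characters $\lambda,\mu$ with $H^1(\Delta,\C_\lambda)\ne0$ and $H^1(\Delta,\C_\mu)\ne0$. These groups inject into $H^1(F,\C_\lambda)$ and $H^1(F,\C_\mu)$.

By (D), a non-zero meromorphic section of a flat line bundle has neither zeros nor poles. So $L_\nu$ has no such section for $\nu\ne1$. Also $H^0(K_F\otimes L_\nu)=0$ for all $\nu$, since the divisor $D$ of a section would satisfy $0\le K_F\cdot D=K_F^2<0$. The Riemann--Roch theorem now gives $H^1(L_\nu)=0$ for $\nu\ne1$. From the exact sequence
$$0\to\C_\nu\to\cO(L_\nu)\to d\cO(L_\nu)\to0$$
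we obtain non-zero holomorphic $1$-forms $\omega_\lambda$ and $\omega_\mu$ with values in $L_\lambda$ and $L_\mu$. Their wedge product lies in $H^0(K_F\otimes L_{\lambda\mu})=0$. Their ratio is therefore a non-zero meromorphic section of $L_{\lambda/\mu}$, which is a contradiction.
\end{proof}

For the rest of this section, let $f:X\to C=\C/\Omega$ be a surjective holomorphic map with connected fibers from a compact complex threefold to an elliptic curve. We assume that
$$1\to\Delta\to\Gamma\to\Omega\to1$$
is exact, where $\Gamma=\pi_1(X)$ and $\Delta$ is the fundamental group of a smooth fiber. Singular fibers are allowed. Let $\widetilde X$ be the universal covering, and let $p:Y=\Delta\backslash\widetilde X\to\C$ be the pull-back of $f$, with fibers $F_s$. The set $U\subset\C$ of regular values of $p$ has discrete complement, and $\pi_1(F_s)=\pi_1(Y)=\Delta$ for $s\in U$.

\begin{proposition}
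If the smooth fibers are blow-ups of primary Kodaira surfaces, then $\Gamma$ is virtually of type I.
\end{proposition}

\begin{proof}
The center $Z$ of $\Delta$ and the quotient $W=\Delta/Z$ are both isomorphic to $\Z^2$. The spectral sequence of this central extension gives a natural isomorphism
$$H^2(\Delta,\R)\cong\Hom(W\otimes Z,\R).$$
The intersection form on this space has signature $(2,2)$ and is $\Gamma$-invariant.

For $s\in U$, the holomorphic $2$-form $\sigma_s$ of $F_s$ is unique up to scale and comes from the minimal model. It defines a point of
$$\{[\sigma]\in{\bf P}(H^2(\Delta,\C)):\ \sigma^2=0,\ \sigma\bar\sigma>0\},$$
and this point depends holomorphically on $s$. The domain is a disjoint union of two bidiscs, and bounded holomorphic functions on $U$ are constant. So $[\sigma_s]$ is constant, and $\Gamma$ preserves the positive plane spanned by its real and imaginary parts. Hence $\Gamma$ acts on $H^2(\Delta,\R)$ through a compact group. As it also preserves a lattice, it acts through a finite group.

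A subgroup of finite index therefore acts trivially on $W\otimes Z$, and hence by $\pm1$ on $W$ and on $Z$. A smaller subgroup of finite index acts trivially on both. That subgroup is torsion-free and nilpotent of rank $6$, and its center has rank at least $2$. It is of type I by Proposition 2.
\end{proof}

We next recall why $\Out(\Z^r\rtimes_A\Z)$ is finite in the two cases which arise from Inoue surfaces. In the first case $r=2$ and $A$ is hyperbolic. In the second case $r=3$ and $A$ has one real eigenvalue, greater than $1$, and two non-real eigenvalues. In both cases $\Z^r$ is a characteristic subgroup. By Dirichlet's unit theorem, $\langle A\rangle$ has finite index in the centralizer of $A$ in ${\rm GL}(r,\Z)$. Finally, the automorphisms which are trivial on $\Z^r$ and on the quotient are inner up to the finite group $\Z^r/(A-1)\Z^r$.

\begin{proposition}
If the smooth fibers are blow-ups of Inoue surfaces of type $S^0$, then $\Gamma$ is virtually of type I. If they are blow-ups of Inoue surfaces of type $S^+$, then $\Gamma$ is virtually of type II.
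\end{proposition}

\begin{proof}
In the first case $\Delta=\Z^3\rtimes_A\Z$ has trivial center and finite outer automorphism group. So $\Gamma$ is virtually $\Delta\times\Z^2$, which is of type I.

In the second case we use the notation of Example 3. Let $\tau:\Delta\to\Z$ generate $H^1(\Delta,\Z)$. The group $\Out(\Delta/\langle g\rangle)$ is finite. An automorphism of $\Delta$ which is trivial on $\langle g\rangle$ and on $\Delta/\langle g\rangle$ has the form $k\mapsto kg^{m\tau(k)}$. After a finite covering of $C$, we may therefore assume that every $\omega\in\Omega$ has a lift $\gamma\in\Gamma$ with
\begin{equation}\label{twist}
\gamma k\gamma^{-1}=kg^{m\tau(k)}\qquad(k\in\Delta)
\end{equation}
for some integer $m=m(\omega)$. We shall show that $m$ is always $0$. Then $\Gamma$ is generated by $\Delta$ and its centralizer, and the centralizer is a central extension of $\Omega$ by $\langle g\rangle$. This means that $\Gamma$ is of type II.
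\smallskip

{\em Step 1: the coordinate $w$ extends to $\widetilde X$.}
For $s\in U$, the description \eqref{inoue} of the minimal model of $F_s$ gives a non-trivial character $\lambda_s$ and a non-zero class in $H^1(\Delta,\R_{\lambda_s})$. There are just two non-trivial characters for which this group is non-zero. They correspond to the eigenvalues of $A$, and for each of them the group is one-dimensional.

The form $dw\wedge dz$ is a section of $K_{F_s}\otimes L_{\lambda_s}$. Since Inoue surfaces contain no curves, no other $L_\nu$ has $H^0(K_{F_s}\otimes L_\nu)\ne0$. By semicontinuity, the set of $s\in U$ at which $\lambda_s$ takes either of its two possible values is closed. As $U$ is connected, $\lambda_s=\lambda$ is constant.

Fix the functions $\lambda,a,b,c$ of \eqref{inoue} for one smooth fiber. After a real affine change of Inoue's coordinate, the universal covering of each smooth fiber carries a holomorphic function $w_s$ with
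\begin{equation}\label{w}
w_s\circ k=\lambda(k)w_s+b(k),\qquad {\rm Im}\,w_s\ne0 .
\end{equation}
The functional equation determines $w_s$, because $H^0(F_s,L_\lambda)=0$.

The cocycle $b$ defines a section of $R^1p_*L_\lambda$. Off a discrete subset of $\C$ this sheaf is locally free and commutes with base change, so there the section vanishes by \eqref{w}. Consequently the $w_s$ fit together into a holomorphic function $w$ on the complement of a discrete set of fibers in $\widetilde X$. This complement is connected, so $w$ takes values in a half-plane. By Riemann's extension theorem, $w$ is holomorphic on all of $\widetilde X$. If $\gamma$ satisfies \eqref{twist}, then $w\circ\gamma$ satisfies the same functional equation as $w$. Hence $w\circ\gamma=w$.
\smallskip

{\em Step 2: a meromorphic function on $\C$.}
By \eqref{inoue}, the functions $u_k=a(k)w+c(k)$ form a cocycle of $\Delta$ with values in $\cO(\widetilde X)$. Let $u\in H^1(Y,\cO)$ be its class, and let $e\in H^1(Y,\cO)$ be the class of $\tau$. For $s\in U$ the space $H^1(F_s,\cO)$ is one-dimensional and spanned by $e$. Since $R^1p_*\cO$ is coherent, we have $u=te$ modulo torsion for a meromorphic function $t$ on $\C$. For $\gamma$ as in \eqref{twist},
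$$u_{\gamma k\gamma^{-1}}\circ\gamma=u_k+m\,c(g)\,\tau(k).$$
Thus $\gamma^*u=u+m\,c(g)e$ and $\gamma^*e=e$, which gives
\begin{equation}\label{t}
t(s+\omega)=t(s)+m(\omega)\,c(g).
\end{equation}

{\em Step 3: $t$ has no poles.}
Suppose that $t$ has a pole at $s_0$. Over a small disc around $s_0$, make the base change $s-s_0=\sigma^N$, where $N$ is divisible by all the multiplicities in $F_{s_0}$, and normalize. We obtain a proper map $p':Y'\to\{|\sigma|<\varepsilon\}$ with connected fibers. Its central fiber $Y_0$ is a generically reduced Cartier divisor in a normal space, so it is reduced, and $H^0(Y_0,\cO)=\C$. The sequence
$$0\to\cO_{Y'}\xrightarrow{\ \sigma\ }\cO_{Y'}\to\cO_{Y_0}\to0$$
then shows that $R^1p'_*\cO$ has no torsion at $0$ (compare \cite[Section 2]{Vi}). So the relation $e=t^{-1}u$ holds in the stalk at $0$. As $t^{-1}$ vanishes at $0$, the class $e$ restricts to zero in $H^1(Y_0,\cO)$.

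The map $H^1(Y_0,\R)\to H^1(Y_0,\cO)$ is injective, because pluriharmonic functions on $Y_0$ are constant. Hence $\tau$ vanishes in $H^1(Y_0,\R)$. It then vanishes on a neighborhood of $Y_0$, and so on a smooth fiber, which is false.
\smallskip

Thus $t$ is entire. Since $c(g)$ is real, \eqref{t} shows that ${\rm Im}\,t$ is a doubly periodic harmonic function. So $t$ is constant, and $m(\omega)=0$ for all $\omega$.
\end{proof}

\section{Proof of Theorem 2}

A manifold as in (II) has non-constant meromorphic functions. If a solvmanifold is a $T^4$-bundle over $T^2$, then the fundamental group of its orientable covering is of type I, and Theorem 1 applies. This proves one implication.

Conversely, let $X$ be a compact complex threefold diffeomorphic to a solvmanifold, with algebraic dimension $a(X)>0$. By Proposition 1, Example 3 and Mostow's theorem, it suffices to show that $\Gamma=\pi_1(X)$ is virtually of type I or of type II.

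We use the algebraic reduction \cite[Sections 3 and 12]{Ue}. There is a smooth bimeromorphic model $X'$ of $X$ and a surjective holomorphic map $f:X'\to S$ with connected fibers onto a projective manifold of dimension $a(X)$, such that all meromorphic functions on $X'$ come from $S$. The general fiber $F$ is an elliptic curve if $a(X)=2$, and a surface with $\kappa(F)\le0$ if $a(X)=1$. We have $\pi_1(X')=\Gamma$.

Let $\Delta\subset\Gamma$ be the image of $\pi_1(F)$. Over a Zariski open set $S^\circ$ the map $f$ is a differentiable fiber bundle, and the fundamental group of $f^{-1}(S^\circ)$ maps onto $\Gamma$. Hence $\Delta$ is normal, and $\pi_1(S^\circ)$ maps onto $Q=\Gamma/\Delta$.

A finite covering of $X$ has the same algebraic dimension, and its algebraic reduction is obtained by Stein factorization. If it corresponds to $\Gamma'\subset\Gamma$, then $\Delta$ is replaced by $\Delta\cap\Gamma'$. We may therefore assume that $Q$ is torsion-free. Then
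$$Q\cong\pi_1(S),$$
by the following standard argument (compare \cite[Section 2]{COP}). The kernel of $\pi_1(S^\circ)\to\pi_1(S)$ is normally generated by the meridians of the divisors in $S\setminus S^\circ$. Each of these divisors is the image of a divisor in $X'$. The boundary of a small disc transverse to the latter is trivial in $\Gamma$, and maps to a positive power of the meridian. So the meridians have finite order in $Q$, and are trivial there. The resulting surjection $\pi_1(S)\to Q$ is inverse to the natural map $Q\to\pi_1(S)$.
\medskip

\noindent{\bfseries The case $a(X)\ge2$.}
Here $\Delta\cong\Z^r$ with $r\le2$, so $Q$ has rank at least $4$. By (3) of Section 2, we may assume that $Q$ is nilpotent. The number $b_1(Q)=b_1(S)$ is even and non-zero.

Suppose that $b_1(Q)=2$. A non-zero holomorphic $1$-form $\omega$ on $S$ has $[\omega\wedge\bar\omega]\ne0$, so the cup product $\Lambda^2H^1(Q,\R)\to H^2(Q,\R)$ is injective. For the Lie algebra $\mathfrak q$ of $Q$ this means that $\mathfrak q^2=\mathfrak q^3$. Then $Q$ is abelian of rank $2$, a contradiction. Hence $b_1(Q)\ge4$.

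Nilpotent subgroups of ${\rm GL}(2,\Z)$ are virtually cyclic. After a further covering, we may therefore assume that the image of $Q$ in ${\rm Aut}(\Delta)$ is generated by one matrix $A$, which is unipotent or hyperbolic. If $A$ is unipotent, then $\Gamma$ is nilpotent with $b_1\ge4$, and it is of type I by Proposition 2.

If $A$ is hyperbolic, then $r=2$ and $Q\cong\Z^4$. Let $Q_0\cong\Z^3$ be the kernel of the action. The commutator map $\Lambda^2Q_0\to\Delta$ takes values in the fixed vectors of $A$, so it is zero. The inverse image in $\Gamma$ of a direct summand $\Z^2\subset Q_0$ is then a normal subgroup $\Z^4$ with quotient $\Z^2$. So $\Gamma$ is of type I.
\medskip

\noindent{\bfseries The case $a(X)=1$.}
The curve $S$ has solvable fundamental group, so its genus is at most $1$ and $\Delta$ has rank at least $4$. The Kodaira dimension of surfaces is a deformation invariant \cite{Ii}, so every smooth fiber $F$ has $\kappa(F)\le0$. The rank of $\Delta$ excludes rational, K3 and Enriques surfaces, ruled surfaces of genus $1$, and their blow-ups.

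Blow-ups of ruled surfaces of genus at least $2$ do not occur either. If they did, the smooth fibers would have $p_g=0$ and $h^{1,0}\ge2$. The coherent sheaf $f_*\Omega^1_{X'/S}$, twisted by a sufficiently ample line bundle, would have two sections restricting to linearly independent $1$-forms on a general fiber. Their wedge product vanishes on the smooth fibers, since $p_g=0$. Their ratio would be a meromorphic function on $X'$ which is not constant on the fibers of $f$, and this is impossible.

By the classification of surfaces and Lemma 2, every smooth fiber is therefore a blow-up of a complex torus or of a hyperelliptic, Kodaira or Inoue surface. The fundamental groups of these surfaces are torsion-free and polycyclic of rank $4$. Hence $\pi_1(F)\to\Delta$ is an isomorphism, and $S$ is an elliptic curve.

Hyperelliptic surfaces, secondary Kodaira surfaces and Inoue surfaces of type $S^-$ are finitely covered by tori, primary Kodaira surfaces and Inoue surfaces of type $S^+$ respectively. By (2) of Section 2, these coverings of $F$ are induced by finite coverings of $X$. So we may assume that the minimal models of the smooth fibers are tori, primary Kodaira surfaces, or Inoue surfaces of type $S^0$ or $S^+$. These four kinds are distinguished by $\Delta$, so all smooth fibers are of the same kind. For tori, $\Gamma$ is of type I. The other three cases are covered by Propositions 4 and 5. This proves Theorem 2. \hfill$\Box$

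\section{Nilmanifolds with complex structures}

\begin{proof}[Proof of Theorem 3]
Let $M$ be a six-dimensional nilmanifold with Lie algebra $\g$. If $\g$ is metabelian, Proposition 2 and Theorem 1 give a complex structure on $M$ with a holomorphic map onto an elliptic curve.

Conversely, suppose that $M$ has a complex structure with a non-constant meromorphic function. Groups of type II are not virtually nilpotent, so by Theorem 2 the group $\pi_1(M)$ is virtually of type I. Hence $\g$ is metabelian.

By Proposition 2, a non-metabelian $\g$ is $5$-step nilpotent. There are five such algebras in dimension six (see \cite{Sa}). Two of them are those in the statement, and their commutator ideals are not abelian. The other three are
$$(0,0,12,13,14,15),\qquad(0,0,12,13,14,23+15),$$
$$(0,0,12,13,14+23,24+15),$$
and these are metabelian.
\smallskip

Now let $M$ be an eight-dimensional $2$-step nilmanifold. By \cite[Theorem B]{BMT}, it has a left-invariant complex structure unless $\g$ is one of
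$$(0,0,0,0,0,13,24,15+25),\qquad(0,0,0,0,0,24,15+23,13),$$
$$(0,0,0,0,0,15+24,14+23,13).$$
In each of these cases
$$a\,de^6+b\,de^7+c\,de^8=e^1\wedge\phi+e^2\wedge\psi,\qquad\phi,\psi\in\langle e^3,e^4,e^5\rangle .$$
So $\ker e^1\cap\ker e^2$ is an abelian ideal of codimension two. We must check that it is rational for the given lattice.

Up to sign, the three coefficients of $\phi\wedge\psi$ are
$$(ab,\ ac,\ bc),\qquad(ac,\ b^2,\ ab),\qquad(ac-b^2,\ ab,\ a^2)$$
respectively, and in each case they are linearly independent. Hence the squares of the forms in $d\g^*$ span $e^1\wedge e^2\wedge\Lambda^2\langle e^3,e^4,e^5\rangle$, which is therefore a rational subspace. The $1$-forms whose wedge product with this subspace vanishes are exactly those in $\langle e^1,e^2\rangle$. So the ideal is rational, $\pi_1(M)$ is of type I, and Theorem 1 applies.
\end{proof}

Together with Salamon's list, this gives the following table for six-dimensional nilmanifolds. It holds for every lattice.
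$$
\begin{array}{c|c|c}
\hline
\mbox{Lie algebras}&\mbox{Left-invariant}&\mbox{Complex structure}\\
&\mbox{complex structure}&\mbox{with }a(X)>0\\
\hline
18\mbox{ classes}&\mbox{yes}&\mbox{yes}\\
14\mbox{ classes}&\mbox{no}&\mbox{yes}\\
2\mbox{ non-metabelian classes}&\mbox{no}&\mbox{no}\\
\hline
\end{array}
$$

\begin{remark}
A positive answer to Yau's question would give complex structures on all six-dimensional nilmanifolds, and we have neither proved nor disproved this for the last row of the table. Theorem 3 shows that any complex structure on these nilmanifolds has algebraic dimension zero. The same holds for a $T^5$-bundle over the circle whose monodromy matrix has no root of unity as an eigenvalue. Indeed, all its finite coverings have $b_1=1$, whereas the manifolds in Theorem 2 have $b_1\ge2$.
\end{remark}

\end{document}
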